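\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\calclayout

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sbs}{\subseteq}
\DeclareMathOperator{\LF}{LF}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diam}{diam}
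\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}

\begin{document}
\title[Maps into Trees and Bounded Orbits on $L^1$]{Lipschitz Maps into Trees and Groups with Bounded Orbits on $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Non-equivariant maps into trees were used by Gartland to construct proper, uniformly Lipschitz affine actions of hyperbolic groups on $\ell^1$. Dru\c{t}u and Mackay asked whether there is an infinite, finitely generated group all of whose uniformly Lipschitz affine actions on $\ell^1$, or even on $L^1$, have bounded orbits. We answer both questions affirmatively. Our main results are as follows: (1) There is an infinite, finitely presented group for which every uniformly Lipschitz action, affine or not, on a metric space coarsely embeddable into an $L^p$-space, $1\leq p<\infty$, has bounded orbits. (2) Every countable group embeds into a finitely generated simple group with the same property. (3) Conversely, a countable group whose uniformly Lipschitz affine actions on $\ell^1$ have bounded orbits has no unbounded isometric action on a space of finite asymptotic dimension.
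\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a group acting on a metric space. The action is \emph{uniformly Lipschitz} if the Lipschitz constants of the elements of $G$ have a common finite bound. Given a Banach space $E$, we follow Dru\c{t}u and Mackay \cite{DM} and say that $G$ has \emph{property $(\bar F_E)$} if every uniformly Lipschitz affine action of $G$ on $E$ has bounded orbits.\footnote{The original definition in \cite{BFGM} asks for a fixed point. For $E=\ell^1$ no countably infinite group satisfies that condition, as the action on $\{\mu\in\ell^1(G):\sum\mu=1\}$ shows.} For $E=L^1$, this is a strengthening of Kazhdan's property (T), which is equivalent to the fixed point property for \emph{isometric} affine actions on $L^1$ \cite{BGM}.

The strengthening has turned out to be very hard to satisfy. Dru\c{t}u and Mackay showed that no acylindrically hyperbolic group has $(\bar F_{\ell^1})$. Gartland \cite{Gar} constructed proper, uniformly Lipschitz affine actions on $\ell^1$ for all hyperbolic groups. Gartland, Vergara, and Zheng \cite{GVZ} extended this to finitely generated groups with Property A, a class containing all finitely generated linear groups and hence all higher rank lattices. These results leave open the following problem from \cite[\S1.4]{DM}:
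\begin{center}
\emph{Find an infinite finitely generated group with $(\bar F_{\ell^1})$, or even $(\bar F_{L^1})$.}
\end{center}
The purpose of this article is to solve it, with a group that is finitely presented.

We recall the idea behind \cite{Gar}. A group acts isometrically, by translations, on the Lipschitz free space of any invariant metric. Gartland identifies that space with $\ell^1$ by means of a random map from the group into a tree. The map ignores the group structure, but it is Lipschitz in expectation, and so the conjugated translations remain uniformly bounded. We use this idea to turn invariant metrics with good random partitions into actions on $\ell^1$, so a solution of the problem has to exclude all such unbounded metrics. To exclude them, we conjugate the translation action of a group containing expanders by a non-equivariant Lipschitz map into a tree.

\subsection{Main Results, Outline of Proofs, and Organization}
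Background is collected in \S\ref{s:prelims}. The material there is essentially known, but we prove Lemma~\ref{lem:test} in full because we need a computable version of it. Our principal result is the following. See \S\ref{ss:lengths} for the definition of coarse embeddings.

\begin{thm}[Theorem~\ref{thm:fp}]\label{thm:A}
There is an infinite, finitely presented group $\Gamma$ such that every uniformly Lipschitz action of $\Gamma$ on a metric space that coarsely embeds into an $L^p$-space, $1\leq p<\infty$, has bounded orbits. In particular, $\Gamma$ has $(\bar F_{\ell^1})$ and $(\bar F_{L^1})$. Moreover, $\Gamma$ can be chosen to contain any given finitely generated, recursively presented group.
\end{thm}

\noindent The actions in Theorem~\ref{thm:A} need not be affine, and they may be defined on an arbitrary subset of an $L^p$-space. If finite presentability is dropped, the same construction gives simple examples.

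\begin{thm}[Theorem~\ref{thm:simple}]\label{thm:B}
Every countable group embeds into an infinite, finitely generated simple group for which every uniformly Lipschitz action on a metric space that coarsely embeds into an $L^p$-space, $1\leq p<\infty$, has bounded orbits.
\end{thm}

A nonlinear conclusion of this kind cannot be avoided. In \S\ref{s:partitions} we use the method of \cite{Gar} to prove a partial converse, which starts from the weakest of the properties above.

\begin{thm}[Theorem~\ref{thm:converse}]\label{thm:C}
Let $G$ be a countable group with $(\bar F_{\ell^1})$. Then every left-invariant pseudometric on $G$ that admits random partitions (Definition~\ref{def:partitions}) is bounded. In particular, every isometric action of $G$ on a metric space of finite asymptotic dimension has bounded orbits.
\end{thm}

We now outline the proof of Theorem~\ref{thm:A}. An action as in the theorem defines a length function $\lambda$ on $\Gamma$, which we must show to be bounded. Let $M$ be a finitely presented group containing expanders. By the Poincar\'e inequality, there are finite sets $D_n\sbs M$, escaping to infinity, such that the pullback of $\lambda$ under any homomorphism $M\to\Gamma$ is bounded along some sequence $a_n\in D_n$. We have no control over which $a_n$ occurs, so we arrange that any choice will do.

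In \S\ref{s:tree}, we map $M$ onto the Cayley tree of a free group by a Lipschitz map that collapses $D_n$ to the $n$th vertex of a walk through the whole tree. Conjugating translations by this map gives a representation of $M$ with a matrix coefficient that runs through the entire free group along every sequence $a_n\in D_n$. The Lipschitz condition, which gave uniform boundedness in \cite{Gar}, here makes the algebra of coefficients finitely generated.

In \S\ref{s:ring}, we place two copies of that algebra in a finitely presented ring $R$, and we prove that every element of the Steinberg group $\St_4(R)$ is a product of at most $144$ root elements. The group $\Gamma$, defined in \S\ref{s:main}, is a quotient of $\St_4(R)$ by finitely many relations. The matrix coefficients show that $\lambda$ is bounded on the root elements, and hence on $\Gamma$.

\subsection{Relationship to Earlier Work}
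Property $(\bar F_E)$ has been established for many groups when $E$ has nontrivial type, which excludes $\ell^1$. See Gromov \cite{Gro} for random groups and Hilbert space, and Lafforgue \cite{Laf}, Oppenheim \cite{Opp}, and de Laat and de la Salle \cite{LS} for higher rank lattices. As far as we know, no infinite, finitely generated group was previously known to have $(\bar F_{\ell^1})$.

Groups containing expanders are due to Gromov \cite{Gro}, and we use Osajda's construction \cite{Osa}. Gromov's random groups have fixed point properties for isometric actions on various uniformly convex spaces \cite{NS}, and they have no non-elementary actions on hyperbolic spaces \cite{GST}. Containing expanders rules out \emph{proper} actions on $L^1$, but not unbounded ones. Indeed, Osajda's groups are acylindrically hyperbolic and so fail $(\bar F_{\ell^1})$ \cite[\S2.2]{DM}.

Several of our tools have classical sources. Passing from root subgroups to the whole group by bounded generation follows Shalom \cite{Sha}. Matrix groups over finitely presented rings were used by Chatterji and Kassabov \cite{CK} to obtain fixed points on finite-dimensional spaces. Encoding a countable set in finitely many generators, as in \S\ref{s:tree}, goes back to the wreath product embeddings of \cite{NN}. The presentation of $R$ is modeled on ascending HNN extensions (compare \cite{Bar}), and the last step of Lemma~\ref{lem:thin} is the commutator trick of \cite{DV,BIP}.

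Finally, Theorem~\ref{thm:C} is a version for non-proper metrics of the results of \cite{Gar,GVZ}, and we claim no novelty for its method. The proofs of Theorems~\ref{thm:A} and~\ref{thm:B} resemble \cite{Gar} in their use of conjugation. The map into a tree that they use is deterministic.

\section{Preliminaries}\label{s:prelims}
\subsection{Lengths and Actions}\label{ss:lengths}
A map $F:X\to Y$ between pseudometric spaces is a \emph{coarse embedding} if there are nondecreasing functions $\omega_\pm:[0,\infty)\to[0,\infty)$ with $\omega_-(t)\to\infty$ as $t\to\infty$ such that
\[
\omega_-(d_X(x,y))\leq d_Y(F(x),F(y))\leq\omega_+(d_X(x,y))\qquad(x,y\in X).
\]
A \emph{length} on a group $G$ is a function $\lambda:G\to[0,\infty)$ with $\lambda(1)=0$, $\lambda(g^{-1})=\lambda(g)$, and $\lambda(gh)\leq\lambda(g)+\lambda(h)$. We call $\lambda$ \emph{embeddable} if $G$, with the pseudometric $\lambda(x^{-1}y)$, coarsely embeds into an $L^p$-space for some $1\leq p<\infty$. We say that $G$ has \emph{property (B)} if every embeddable length on $G$ is bounded. The pullback of an embeddable length under a homomorphism is embeddable, so (B) passes to quotients.

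\begin{lemma}\label{lem:actions}
Suppose that $G$ has property (B) and that the metric space $(Y,d)$ coarsely embeds into an $L^p$-space, $1\leq p<\infty$. Then every uniformly Lipschitz action of $G$ on $Y$ has bounded orbits.
\end{lemma}

\begin{proof}
Let $K$ bound the Lipschitz constants, and let $o\in Y$. The function $\lambda(g):=\sup_{h\in G}d(hgo,ho)$ is a length, and
$d(xo,yo)\leq\lambda(x^{-1}y)\leq Kd(xo,yo)$ for all $x,y\in G$. Hence $\lambda$ is embeddable, and therefore bounded.
\end{proof}

\subsection{Algebras and Embedding Theorems}
Throughout, $\kk$ is the field with two elements. Algebras are associative, unital $\kk$-algebras, and subalgebras and homomorphisms are unital unless stated otherwise. Tensor products are over $\kk$, and $R^\times$ denotes the group of units of $R$. The \emph{Leavitt algebra} is
\[
\Lv:=\kk\langle s_0,s_1,t_0,t_1 \mid t_is_j=\delta_{ij},\ s_0t_0+s_1t_1=1\rangle.
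\]
It is nonzero because it acts on any vector space $V$ with $V\cong V\oplus V$. By a \emph{Leavitt subalgebra} we mean a homomorphic image of $\Lv$. The elements $\sigma_i:=s_0^is_1$ and $\sigma_i^*:=t_1t_0^i$ satisfy
\begin{equation}\label{eq:sigma}
\sigma_i^*\sigma_j=\delta_{ij}\qquad(i,j\geq0).
\end{equation}

A finitely generated group or algebra is \emph{recursively presented} if it has a recursively enumerable set of defining relations. We need two versions of Higman's embedding theorem.

\begin{lemma}[Ol'shanskii, \cite{Ols}]\label{lem:Ols}
Every finitely generated, recursively presented group embeds into a finitely presented group by a homomorphism that is biLipschitz for the word metrics.
\end{lemma}

\begin{lemma}[Belyaev, \cite{Bel}]\label{lem:Bel}
Every finitely generated, recursively presented $\kk$-algebra admits an injective, not necessarily unital, homomorphism into a finitely presented $\kk$-algebra.
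\end{lemma}

\subsection{Steinberg Groups}
Let $R$ be an algebra, and write $[x,y]:=xyx^{-1}y^{-1}$. The \emph{Steinberg group} $\St_4(R)$ is generated by the \emph{root elements} $x_{ij}(a)$, where $a\in R$ and $i\neq j\in\{1,2,3,4\}$, subject to the relations
\begin{align*}
x_{ij}(a)x_{ij}(b)&=x_{ij}(a+b),\\
[x_{ij}(a),x_{kl}(b)]&=1 &&(j\neq k,\ i\neq l),\\
[x_{ij}(a),x_{jk}(b)]&=x_{ik}(ab) &&(i\neq k).
\end{align*}
It is finitely generated whenever $R$ is. Sending $x_{ij}(a)$ to the elementary matrix $e_{ij}(a)$ defines a homomorphism $\St_4(R)\to\GL_4(R)$. We write $E_n(R)\leq\GL_n(R)$ for the group generated by the elementary matrices.

\begin{lemma}[Krsti\'c--McCool, \cite{KM}]\label{lem:KM}
If $R$ is a finitely presented ring, then $\St_4(R)$ is a finitely presented group.
\end{lemma}

For $I\subsetneq\{1,2,3,4\}$, let $\St_I$ be the subgroup generated by the $x_{ij}(a)$ with $i,j\in I$. Each $g\in\St_I$ has a matrix $\bar g\in\GL_I(R)$. For $l\notin I$ and $a\in R^I$, put $\col_l(a):=\prod_{i\in I}x_{il}(a_i)$ and $\row_l(a):=\prod_{i\in I}x_{li}(a_i)$. Then
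\begin{equation}\label{eq:colrow}
g\col_l(a)g^{-1}=\col_l(\bar ga),\qquad g\row_l(a)g^{-1}=\row_l(a\bar g^{-1}),
\end{equation}
as one checks on the generators of $\St_I$ from the defining relations. We also need a criterion for a diagonal matrix to be a product of elementary ones.

\begin{lemma}\label{lem:E2}
If $z\in R^\times$ commutes with a Leavitt subalgebra of $R$, then $\operatorname{diag}(z,1)\in E_2(R)$.
\end{lemma}

\begin{proof}
Invertible diagonal matrices normalize $E_2(R)$, so we may compute with their classes modulo $E_2(R)$. Let $c$ be the class of $\operatorname{diag}(z,1)$. Conjugating by $e_{21}(1)e_{12}(1)e_{21}(1)$ shows that $\operatorname{diag}(1,z)$ has class $c$. For $i=0,1$, the involution
\[
e_{21}(t_i)e_{12}(s_i)e_{21}(t_i)=\begin{pmatrix}1+s_it_i&s_i\\ t_i&0\end{pmatrix}
\]
conjugates $\operatorname{diag}(1,z)$ to $\operatorname{diag}(z_i,1)$, where $z_i:=1+s_it_i(1+z)$. Since $z_0z_1=z$, we get $c^2=c$, and thus $c=1$.
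\end{proof}

\subsection{Expanders in Finitely Presented Groups}
Let $M$ be a group with a finite symmetric generating set $S$. For a word $a$ in $S$, we use the same letter for the element that it represents, and $|a|$ denotes the word length of that element.

\begin{definition}
A \emph{test sequence} for $M$ is a sequence $(D_n)_{n\geq1}$ of nonempty finite sets of words in $S$ such that
\begin{itemize}
\item[(i)] $0<\min_{a\in D_n}|a|\leq\max_{a\in D_n}|a|<\min_{a\in D_{n+1}}|a|$ for every $n$, and
\item[(ii)] $\sup_n\min_{a\in D_n}\lambda(a)<\infty$ for every embeddable length $\lambda$ on $M$.
\end{itemize}
\end{definition}

The labelling in the next proof is a variant of Osajda's \cite{Osa}.

\begin{lemma}\label{lem:test}
Every finitely generated group $H$ embeds into a finitely generated group $M$ with a test sequence. If $H$ is recursively presented, then $M$ can be taken finitely presented and the test sequence computable.
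\end{lemma}

\begin{proof}
By \cite{LPS}, there is a computable sequence of connected $6$-regular graphs $X_n$ with a uniform spectral gap such that the integers $k_n:=\lfloor\operatorname{girth}(X_n)/10\rfloor$ satisfy $2\leq k_1<k_2<\cdots$ and $|X_n|\leq C_0^{k_n}$ for a constant $C_0$. In this proof, paths are directed and do not backtrack. For a large fixed $N$, we color the edges of $X_1,X_2,\dots$ successively with $N$ colors so that
\begin{itemize}
\item[(a)] adjacent edges have different colors, and
\item[(b)] for $j\leq n$, a path of length $k_j$ in $X_j$ and a different path of length $k_j$ in $X_n$ never have the same sequence of colors.
\end{itemize}

Suppose $X_1,\dots,X_{n-1}$ have been colored, and color the edges of $X_n$ independently and uniformly. We consider three kinds of bad events, and we assign a \emph{size} to each. An event of size $1$ says that two given adjacent edges have the same color. An event of size $k_j$, $j<n$, says that the color sequence of a given path of length $k_j$ occurs in $X_j$. Its probability is at most $(6C_0/N)^{k_j}$. An event of size $k=k_n$ says that two given paths $(e_i)_{i\leq k}$ and $(e'_i)_{i\leq k}$, with $e_i\neq e_i'$ as directed edges for every $i$, have the same color sequence. Under (a), two paths with the same colors and the same $i$th directed edge coincide, so avoiding all bad events gives (a) and (b).

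For an event of the last kind, the union of the two paths is a forest, so $e'_i$ is the reverse of $e_i$ for at most one $i$. The event therefore imposes at least $k-1$ equalities between colors of distinct edges, and each edge occurs in at most two of them. At least $(k-1)/2$ of these equalities are independent, so its probability is at most $N^{-(k-1)/2}$.

Counting paths, we find $C_1\geq6C_0$, independent of $n$ and $N$, such that each edge is involved in at most $C_1^k$ bad events of size $k$. Fix $N\geq(9C_1)^4$. A bad event of size $k$ then involves at most $2k$ edges and has probability at most $N^{-k/4}\leq(9C_1)^{-k}$. Give it the weight $z=(4C_1)^{-k}$. The product of $1-z$ over the bad events involving a given edge is at least $1-\sum_{k\geq1}4^{-k}=2/3$. Since $(4C_1)^{-k}(2/3)^{2k}=(9C_1)^{-k}$, the Lov\'asz local lemma \cite[Lemma~5.1.1]{AS} yields the required coloring of $X_n$. This works for every choice of the earlier colorings, so exhaustive search produces a computable sequence of colorings.

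Orient the edges in any computable way. Let $M_0$ be the group generated by the colors, with the labels of all cycles of all the $X_n$ as relators. It is recursively presented. By (a) the labelling is reduced, and by (b) a path in $X_n$ whose label occurs elsewhere has length less than $k_n$. Thus the graphical $C'(1/6)$ condition holds, and each $X_n$ embeds isometrically into the Cayley graph of $M_0$ by a label-preserving map $\iota_n$ \cite[Lemma~2.15]{GS}.

Take $M:=M_0\times H$ in general. If $H$ is recursively presented, take instead the finitely presented overgroup of $M_0\times H$ given by Lemma~\ref{lem:Ols}. Choose $S$ to contain the colors. There is a rational $c>0$ such that
\[
c\,d_{X_n}(x,y)\leq|\iota_n(x)^{-1}\iota_n(y)|\leq d_{X_n}(x,y)\qquad(x,y\in X_n).
\]
Let $D_n$ be the set of labels of the geodesics of $X_n$ of length at least $k_n$. After passing to a computable subsequence with $ck_{n+1}>\diam(X_n)$, condition (i) holds.

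For (ii), let $\lambda$ be an embeddable length, with coarse embedding $F$ into an $L^p$-space and moduli $\omega_\pm$. The map $F\circ\iota_n$ sends adjacent vertices to points at distance at most $b:=\omega_+(\max_S\lambda)$. By the $L^p$ Poincar\'e inequality for expanders \cite{Mat}, there is $C_p$, independent of $n$, with
\[
|X_n|^{-2}\sum_{x,y\in X_n}\|F(\iota_n(x))-F(\iota_n(y))\|^p\leq(C_pb)^p.
\]
Balls of radius $k_n$ in $X_n$ are trees, so at least half of all pairs $(x,y)$ satisfy $d_{X_n}(x,y)\geq k_n$. Hence some $a\in D_n$ has $\omega_-(\lambda(a))\leq2C_pb$, which proves (ii).
\end{proof}

\section{Random Partitions and Unbounded Actions on $\ell^1$}\label{s:partitions}
In this section we prove Theorem~\ref{thm:C}. The later sections do not depend on it.

\begin{definition}\label{def:partitions}
A countable pseudometric space \emph{admits random partitions} if, for all $r<\infty$ and $\eps>0$, there are $r'<\infty$ and a random partition into sets of diameter at most $r'$ such that any two points at distance at most $r$ are separated with probability at most $\eps$.
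\end{definition}

\begin{example}\label{ex:asdim}
A countable space of asymptotic dimension $m<\infty$ admits random partitions. Indeed, given $t>0$, cover it by uniformly bounded families $\cU_0,\dots,\cU_m$ such that distinct members of the same family are more than $2t+r$ apart. Choose $s\in[0,t]$ uniformly. Assign $x$ to the member of $\cU_i$ within distance $s$ of $x$, for the least possible $i$. Points $x,y$ at distance at most $r$ are separated only if $s$ lies between $\dist(x,\bigcup\cU_i)$ and $\dist(y,\bigcup\cU_i)$ for some $i$. This has probability at most $(m+1)r/t$.
\end{example}

Let $\varrho$ be a left-invariant metric on a group $G$. The \emph{Lipschitz free space} $\LF(G,\varrho)$ is the closed span of vectors $\delta_x$, $x\in G$, with $\delta_1=0$ and $\|\delta_x-\delta_y\|=\varrho(x,y)$. Every Lipschitz map from $G$ into a Banach space that vanishes at $1$ extends to a bounded operator on it \cite[Chapter~3]{Wea}. The rule $g\cdot\delta_x=\delta_{gx}$ extends to an isometric affine action of $G$ (see \cite[\S7]{Gar}).

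\begin{theorem}\label{thm:converse}
Let $\lambda$ be an unbounded length on a countable group $G$, and suppose that the pseudometric $\lambda(x^{-1}y)$ admits random partitions. Then there is an unbounded left-invariant metric $\varrho$ on $G$ such that $\LF(G,\varrho)$ is isomorphic to $\ell^1$. Consequently, $G$ does not have $(\bar F_{\ell^1})$.
\end{theorem}

\begin{proof}
We use the metric $d(x,y):=1+\lambda(x^{-1}y)$, $x\neq y$. Let $r_0:=1/2$, and let $\cP_0$ be the partition into singletons. For $k\geq1$, choose a random partition $\cP_k$ and $r_k\geq4r_{k-1}$ such that the cells have diameter at most $r_k/2$, and points at distance at most $r_{k-1}$ are separated with probability at most $4^{-k}$. Define
\[
\varrho(x,y):=\sum_{k\geq0}2^k\min\{1,d(x,y)/r_k\}.
\]
If $x\neq y$ and $\kappa$ is the least integer with $d(x,y)\leq r_\kappa$, then $2^{\kappa-1}\leq\varrho(x,y)\leq3\cdot2^\kappa$. So $\varrho$ is an unbounded left-invariant metric.

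Enumerate $G$ starting with $1$, and let $c_k(x)$ be the first element of the cell of $\cP_k$ containing $x$. Then $c_0(x)=x$, and almost surely $c_k(x)=1$ for all large $k$. Define a random map $\phi:G\to\ell^1(\N\times G\times G)$ by
\[
\phi(x):=\sum_{k\geq0}2^k\left(\mathbf e_{k,c_k(x),c_{k+1}(x)}-\mathbf e_{k,1,1}\right).
\]
It vanishes at $1$ and is Lipschitz in expectation:
\[
\E\|\phi(x)-\phi(y)\|\leq\sum_{k\leq\kappa}2^{k+1}+\sum_{k>\kappa}2^{k+1}\cdot2\cdot4^{-k}\leq10\varrho(x,y).
\]
Hence $\delta_x\mapsto\E[\phi(x)]$ extends to a bounded operator $T$ on $\LF(G,\varrho)$. Let $U$ be the operator sending $\mathbf e_{k,a,b}$ to $2^{-k}(\delta_a-\delta_b)$ if $d(a,b)\leq r_{k+1}$, and to $0$ otherwise. Then $\|U\|\leq6$. Since $d(c_k(x),c_{k+1}(x))\leq r_{k+1}$, the sum $U\phi(x)$ telescopes to $\delta_x$ almost surely. Thus $UT$ is the identity, and $\LF(G,\varrho)$ is isomorphic to an infinite-dimensional complemented subspace of $\ell^1$. By Pe\l czy\'nski's theorem \cite{Pel}, it is isomorphic to $\ell^1$. Conjugating the isometric action by this isomorphism gives a uniformly Lipschitz affine action with unbounded orbits.
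\end{proof}

\noindent Theorem~\ref{thm:C} follows, its second assertion by applying Example~\ref{ex:asdim} to an orbit.

\section{Conjugating Translations by a Map into a Tree}\label{s:tree}
From now on, $M$ is a group with a finite symmetric generating set $S$ and a test sequence $(D_n)$. We speak of the \emph{effective case} when $M$ is finitely presented and $(D_n)$ is computable. The main result of this section is Lemma~\ref{lem:coefficient}, which produces a matrix coefficient of $M$ running through a free group. Lemma~\ref{lem:freegroup} then passes from the free group to an algebra.

Let $\Phi$ be the free group on $y_1,\dots,y_4$, and put $Y:=\{1,y_1^{\pm1},\dots,y_4^{\pm1}\}$. Fix a computable walk $\gamma:\{0,1,2,\dots\}\to\Phi$ through its Cayley tree, with
\[
\gamma(0)=1,\qquad\gamma(n+1)\gamma(n)^{-1}\in Y,\qquad\{\gamma(n):n\geq1\}=\Phi.
\]
For $x\in M$, let $n(x)$ be the number of indices $n$ with $\min_{a\in D_n}|a|\leq|x|$. Our map into the tree is $\xi(x):=\gamma(n(x))$. By condition (i) of a test sequence,
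\begin{equation}\label{eq:xi}
\xi(1)=1,\qquad\xi(sx)\xi(x)^{-1}\in Y\ \ (s\in S),\qquad\xi(a)=\gamma(n)\ \ (a\in D_n).
\end{equation}

\begin{lemma}\label{lem:coefficient}
There are a nonzero finitely generated algebra $C$, elements $u,v\in C$, and a homomorphism $\rho:M\to(C\otimes\kk[\Phi])^\times$ with the following properties.
\begin{itemize}
\item[(1)] $(u\otimes1)\rho(a)(v\otimes1)=1\otimes\gamma(n)$ for all $n\geq1$ and $a\in D_n$.
\item[(2)] $\rho(M)$ commutes with a Leavitt subalgebra of $C\otimes1$.
\item[(3)] The homomorphism $\bar\rho:M\to C^\times$ obtained by sending $\Phi$ to $1$ is injective.
\end{itemize}
In addition, we may require one of the following.
\begin{itemize}
\item[(4)] In the effective case, $C$ is finitely presented.
\item[(4$'$)] For every $h\neq1$ in $M$, the two-sided ideal generated by $1+\bar\rho(h)$ is $C$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V$ be the $\kk$-vector space with basis $(\mathbf b_x)_{x\in M}$. The algebra $\End(V)\otimes\kk[\Phi]$ acts faithfully on $V\otimes\kk[\Phi]$. Let $M$ act on this space by translating the first factor, and conjugate that action by the linear bijection $\mathbf b_x\otimes w\mapsto\mathbf b_x\otimes\xi(x)w$. The result is the representation
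\[
\rho'(a)(\mathbf b_x\otimes w)=\mathbf b_{ax}\otimes\xi(ax)\xi(x)^{-1}w.
\]
For $s\in S$ and $y\in Y$, let $T_{s,y}\in\End(V)$ send $\mathbf b_x$ to $\mathbf b_{sx}$ if $\xi(sx)\xi(x)^{-1}=y$, and to $0$ otherwise. The Lipschitz condition in \eqref{eq:xi} gives the finite expansion
\begin{equation}\label{eq:expansion}
\rho'(s)=\sum_{y\in Y}T_{s,y}\otimes y.
\end{equation}
Let $e$ be the coordinate projection onto $\mathbf b_1$, and let $P$ send every $\mathbf b_x$ to $\mathbf b_1$. By \eqref{eq:xi},
\begin{equation}\label{eq:coefficient}
(P\otimes1)\rho'(a)(e\otimes1)=e\otimes\gamma(n)\qquad(a\in D_n).
\end{equation}

We next choose algebras $C'\sbs C''$. To obtain (4$'$), let $C'=C''$ be the subalgebra of $\End(V)$ generated by $e$, $P$, and the $T_{s,y}$.

To obtain (4), treat $e,P,T_{s,y}$ as abstract generators. For a word $a$, define $\rho'(a)$ as the product of the expressions \eqref{eq:expansion}. Let $C'$ be the algebra whose relations are obtained by comparing the coefficients of each $w\in\Phi$ in \eqref{eq:coefficient}, and in the equations $\rho'(a)=1\otimes1$ for the words $a$ that are trivial in $M$. These relations are recursively enumerable, and they make $\rho'$ a homomorphism $M\to(C'\otimes\kk[\Phi])^\times$. They hold in $\End(V)$, so $C'$ maps onto the concrete algebra of the previous paragraph. By Lemma~\ref{lem:Bel}, $C'$ embeds, perhaps not unitally, into a finitely presented algebra $C''$.

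In both cases $e\neq0$ in $C''$. The algebra $C''$ acts faithfully on the direct sum of countably many copies of itself. This space has countable dimension and $e$ has infinite rank on it, so there are operators $p,q$ on it with $peq=1$. Therefore $C''$ embeds into the algebra $C'''$ obtained from it by adjoining two generators $p,q$ and the relation $peq=1$. Put $C:=\Lv\otimes C'''$, which contains $C'''$. Writing $1'$ for the unit of $C'$, define
\[
\rho(a):=\rho'(a)+(1-1')\otimes1,\qquad u:=pP,\qquad v:=eq.
\]
Then (1) follows from \eqref{eq:coefficient}, while (2) and (4) hold by construction. Property (3) holds because $\sum_yT_{s,y}$ acts on $V$ as translation by $s$. For (4$'$), translation by $h\neq1$ moves $\mathbf b_1$, so $e\bar\rho(h)e=0$ and $pe(1+\bar\rho(h))eq=1$.
\end{proof}

\begin{lemma}\label{lem:freegroup}
Let $B$ be a finitely generated algebra with a Leavitt subalgebra. Then there are a homomorphism $\psi:\Phi\to B^\times$ and elements $\alpha,\beta\in B$ such that $\{\alpha\psi(w)\beta:w\in\Phi\}=B$.
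\end{lemma}

\begin{proof}
Let $b_1,\dots,b_m$ generate $B$, with $m\geq1$, and put $k:=m+2$. Map $y_1,y_2,y_3$ to generators of $\GL_k(\kk)$, for example two permutation matrices and $e_{12}(1)$. Map $y_4$ to $z:=\prod_{i\leq m}e_{1,i+1}(b_i)$. The image of $\Phi$ in $\GL_k(B)$ contains $[z,e_{i+1,k}(1)]=e_{1k}(b_i)$ and all permutation matrices. The set of $b$ such that the image contains every $e_{ij}(b)$ is a subalgebra, and hence it equals $B$. By \eqref{eq:sigma}, the map
\[
(a_{ij})\mapsto\sum_{i,j=1}^k\sigma_ia_{ij}\sigma_j^*+1-\sum_{i=1}^k\sigma_i\sigma_i^*
\]
is a homomorphism $\GL_k(B)\to B^\times$. Let $\psi$ be the composite. Multiplying by $\alpha:=\sigma_1^*$ on the left and $\beta:=\sigma_k$ on the right recovers the entry $a_{1k}$.
\end{proof}

\section{A Self-Similar Ring and its Steinberg Group}\label{s:ring}
The two preceding lemmas can be combined whenever $B$ commutes with a copy of $C$. We now build a ring that is a product of three subalgebras of this kind (Lemma~\ref{lem:product}). We then show that its Steinberg group is boundedly generated by root elements (Theorem~\ref{thm:boundedgen}).

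\subsection{The Ring}
Let $Q:=\Lv\otimes C$. Let $\mathsf F$ be Thompson's group of dyadic piecewise linear homeomorphisms of $[0,1]$ (see \cite{CFP}), extended by the identity to $\R$, and let $\tau(x):=2x$. Choose generators $g_1,\dots,g_m$ of $\mathsf F$ with $g_1(1/2)=1/4$. Each $\tau^{-1}g_i\tau$ is an element of $\mathsf F$ supported in $[0,1/2]$, and we fix a word $W_i$ in $g_1^{\pm1},\dots,g_m^{\pm1}$ representing it.

Let $R$ be the algebra generated by two copies $Q^{(0)},Q^{(1)}$ of $Q$ and by invertible letters $g_1,\dots,g_m,\tau$, subject to
\begin{gather}
\tau^{-1}q^{(0)}\tau=q^{(0)},\qquad\tau^{-1}q^{(1)}\tau=g_1q^{(1)}g_1^{-1},\qquad\tau^{-1}g_i\tau=W_i,\label{eq:R1}\\
q^{(1)}\text{ commutes with }\tau^{-1}z\tau.\label{eq:R2}
\end{gather}
Here $q$ runs over a finite generating set of $Q$, and $z$ runs over the two copies of this set and the $g_i$. Thus $R$ is finitely generated, and it is finitely presented if $C$ is.

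These relations hold in the crossed product
\[
\Big(\bigotimes_{x\in\Z[1/2]}Q\Big)\rtimes\langle\mathsf F,\tau\rangle,
\]
where the group permutes the tensor factors, $Q^{(0)}$ is the factor at $0$, and $Q^{(1)}$ is the factor at $1/2$. Indeed, $\tau^{-1}Q^{(1)}\tau$ is the factor at $1/4$, and each $\tau^{-1}g_i\tau$ fixes $1/2$. Consequently, both copies of $Q$ embed into $R$. We write $Q^{(j)}=\Lv^{(j)}\otimes C^{(j)}$.

Let $A\sbs R$ be the subalgebra generated by $Q^{(0)}$, $Q^{(1)}$, and the $g_i^{\pm1}$, and put $A_j:=\tau^jA\tau^{-j}$ for $j\in\Z$. By \eqref{eq:R1}, $A_{j-1}\sbs A_j$. It follows that every $r\in R$ can be written, for all sufficiently large $J$, as
\begin{equation}\label{eq:normalform}
r=\sum_{|i|\leq J}a_i\tau^i,\qquad a_i\in A_J.
\end{equation}
Let $B_0$ be the subalgebra generated by $\Lv^{(0)}$ and $\tau^{\pm1}$. Let $B_1$ be the subalgebra generated by $\Lv^{(1)}$ and $A_{-1}$.

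\begin{lemma}\label{lem:product}
For $j=0,1$, the algebra $B_j$ is finitely generated and commutes with $C^{(j)}$. Every element of $R$ has the form $bb'b''$ with $b,b''\in B_0$ and $b'\in B_1$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:R1} and \eqref{eq:R2}. For the second, take $r$ as in \eqref{eq:normalform} and write $a_i=\tau^Ja_i'\tau^{-J}$ with $a_i'\in A$. Using the elements \eqref{eq:sigma} of $\Lv^{(0)}\sbs A\cap B_0$, we have
\[
r=\tau^J\Big(\sum_ia'_i\sigma^*_{i+J}\Big)\Big(\sum_i\sigma_{i+J}\tau^{i-J}\Big).
\]
The middle factor lies in $A\sbs\tau B_1\tau^{-1}$, and the outer factors lie in $B_0$.
\end{proof}

\subsection{Thin Idempotents}
For an idempotent $f\in R$, let $\St(f)\leq\St_4(R)$ be generated by the root elements $x_{ij}(a)$ with $a\in fRf$. We will use the following fact twice:
\begin{equation}\label{eq:commute}
cf=fc=0\quad\Longrightarrow\quad x_{ij}(c)\text{ commutes with }\St(f).
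\end{equation}
For $a\in fRf$ and $(k,l)\neq(j,i)$, the defining relations show that $x_{ij}(c)$ commutes with $x_{kl}(a)$. The remaining case follows by writing $x_{ji}(a)=[x_{jl}(a),x_{li}(f)]$ with $l\neq i,j$.

\begin{definition}
An idempotent $f\in R$ is \emph{thin} if there are $w,w^*\in R$ with $w^*w=1$ and $fw=w^*f=0$.
\end{definition}

\begin{lemma}\label{lem:thin}
If $f$ is thin, then every element of $\St(f)$ is a product of at most $72$ root elements.
\end{lemma}

\begin{proof}
We first free the fourth coordinate. Let $w,w^*$ witness that $f$ is thin, and take $\sigma_k,\sigma_k^*\in\Lv^{(0)}$. Put $z:=w\sigma_0f$ and $z^*:=f\sigma_0^*w^*$, so that $z^*z=f$ and $fz=z^*f=0$. The element $\zeta:=x_{41}(z^*)x_{14}(z)x_{41}(z^*)$ of $\St_{\{1,4\}}$ has the matrix
\[
\bar\zeta=\bar\zeta^{-1}=\begin{pmatrix}1+zz^*&z\\ z^*&1+f\end{pmatrix}.
\]
Let $a\in fRf$ and $i\in\{2,3\}$. By \eqref{eq:colrow}, conjugation by $\zeta$ fixes $x_{1i}(a)$ and $x_{i1}(a)$, sends $x_{4i}(a)$ to $x_{1i}(za)$, and sends $x_{i4}(a)$ to $x_{i1}(az^*)$. It also fixes $x_{23}(a)$ and $x_{32}(a)$. These elements generate $\St(f)$, because $x_{14}(a)$ and $x_{41}(a)$ are commutators of them. Hence
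\[
\zeta\St(f)\zeta^{-1}\sbs G_0:=\langle x_{ij}(a):i,j\leq3,\ a\in f_0Rf_0\rangle,\qquad f_0:=f+zz^*.
\]
The idempotent $f_0$ is annihilated by $w\sigma_k$ on the right and by $\sigma_k^*w^*$ on the left, for every $k\geq1$. It now suffices to write each $g\in G_0$ as a product of at most $66$ root elements.

Write $g=x_1\cdots x_n$, where $n\geq1$ and each $x_k$ is one of the generators of $G_0$ above. Put $v_0:=v_0^*:=f_0$, and for $1\leq k\leq n$ put $v_k:=w\sigma_kf_0$ and $v_k^*:=f_0\sigma_k^*w^*$. Then $v_k^*v_l=\delta_{kl}f_0$, so the elements $f_k:=v_kv_k^*$ are pairwise orthogonal idempotents. With indices modulo $n+1$, the element
\[
\pi:=\sum_{k=0}^nv_{k+1}v_k^*+1-\sum_{k=0}^nf_k
\]
is a unit with $\pi f_k\pi^{-1}=f_{k+1}$. For $i\leq3$, the element
\[
\eta_i:=x_{i4}(\pi)x_{4i}(\pi^{-1})x_{i4}(\pi+1)x_{4i}(1)x_{i4}(1)\in\St_{\{i,4\}}
\]
has the matrix $\operatorname{diag}(\pi,\pi^{-1})$. By \eqref{eq:colrow}, $\eta:=\eta_1\eta_2\eta_3$ satisfies
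\[
\eta x_{ij}(a)\eta^{-1}=x_{ij}(\pi a\pi^{-1})\qquad(i,j\leq3,\ a\in R).
\]
Thus $\eta^kG_0\eta^{-k}\sbs\St(f_k)\cap\St_{\{1,2,3\}}$, and by \eqref{eq:commute} these subgroups commute pairwise for $0\leq k\leq n$. Therefore
\[
\Theta(h_0,\dots,h_n):=\prod_{k=0}^n\eta^kh_k\eta^{-k}
\]
defines a homomorphism $G_0^{n+1}\to\St_{\{1,2,3\}}$.

Let $b_k:=x_{k+1}\cdots x_n$, so that $b_0=g$ and $b_n=1$, and let $b:=\Theta(b_0,\dots,b_n)$. Then $\eta b\eta^{-1}=\Theta(1,b_0,\dots,b_{n-1})$, and so $b\eta b^{-1}\eta^{-1}=\Theta(g,x_1^{-1},\dots,x_n^{-1})$. That is,
\[
g=(b\eta b^{-1})\cdot\eta^{-1}\cdot\Theta(1,x_1,\dots,x_n).
\]
The element $\eta$ is a product of $15$ root elements of the forms $x_{i4}(\cdot)$ and $x_{4i}(\cdot)$. By \eqref{eq:colrow}, $b\eta b^{-1}$ is then a product of at most $45$ root elements. The last factor is a product of pairwise commuting root elements with indices at most $3$. Collecting those with the same pair of indices leaves at most $6$. The total is $45+15+6=66$.
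\end{proof}

\subsection{Fragmentation}
It remains to split an arbitrary element into two thin pieces. We do so by cutting along a Rokhlin tower for $\tau$, chosen much taller than the distance that the given word can travel in it.

\begin{lemma}\label{lem:fragmentation}
For every $g\in\St_4(R)$, there are thin idempotents $f',f''$ such that $g\in\St(f')\St(f'')$.
\end{lemma}

\begin{proof}
By \eqref{eq:normalform}, there are $J,d,n\geq1$ such that $g=x_n\cdots x_1$, where $x_k$ is a root element with entry $a_k\tau^{d_k}$, $a_k\in A_J$, and $|d_k|\leq d$. Put $N:=nd$.

We begin with the tower. By \eqref{eq:R2}, the Leavitt subalgebra $\tau^j\Lv^{(1)}\tau^{-j}\sbs A_j$ commutes with $A_{j-1}$. So these subalgebras commute with one another, and they commute with $A_J$ when $j>J$. Write $s_{i,j},t_{i,j}$ for the conjugates by $\tau^j$ of the generators $s_i,t_i$ of $\Lv^{(1)}$. With $K:=J+N+2$, set
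\[
w:=s_{0,K}\prod_{j=1}^{2N+2}s_{1,K+j},\qquad w^*:=t_{0,K}\prod_{j=1}^{2N+2}t_{1,K+j},\qquad p_i:=\tau^iww^*\tau^{-i}.
\]
Then $w^*w=1$. For $|i|\leq N+1$, the $p_i$ are idempotents commuting with $A_J$. They are pairwise orthogonal: if $i<i'$, then $p_{i'}$ has the factor $s_{0,K+i'}t_{0,K+i'}$, while $p_i$ has the factor $s_{1,K+i'}t_{1,K+i'}$. An idempotent orthogonal to some $p_i$ is thin, as witnessed by $\tau^iw$ and $w^*\tau^{-i}$.

Put $P_r:=\sum_{|i|\leq r}p_i$ for $0\leq r\leq N$, and $P:=P_N$. Both $1-P_0$ and $P$ are thin, being orthogonal to $p_0$ and $p_{N+1}$, respectively. Let $\tilde x_k\in\St(P)$ be obtained from $x_k$ by replacing its entry $b$ with $PbP$. We claim that
\begin{equation}\label{eq:cone}
h_k:=(x_k\cdots x_1)(\tilde x_k\cdots\tilde x_1)^{-1}\in\St(1-P_{N-kd})\qquad(0\leq k\leq n).
\end{equation}
The case $k=n$ proves the lemma.

The claim is trivial for $k=0$. Assume it for $k-1$, and write $x_k=x_{ij}(b)$ with $b=a_k\tau^{d_k}$. Put
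\[
r:=N-(k-1)d,\qquad f:=1-P_r,\qquad\hat f:=1-P_{r-d}.
\]
Then $f\hat f=\hat ff=f$. We have $bp_l=p_{l+d_k}b$ whenever $|l|,|l+d_k|\leq N$. Hence $P_{r-d}bf=fbP_{r-d}=0$, or equivalently
\begin{equation}\label{eq:propagation}
bf=\hat fbf,\qquad fb=fb\hat f.
\end{equation}
So $c:=b-\hat fb\hat f$ satisfies $cf=fc=0$. By \eqref{eq:commute}, $x_{ij}(c)$ commutes with $h_{k-1}\in\St(f)$, and therefore
\[
x_kh_{k-1}x_k^{-1}=x_{ij}(\hat fb\hat f)\,h_{k-1}\,x_{ij}(\hat fb\hat f)^{-1}\in\St(\hat f).
\]
Next, $x_k\tilde x_k^{-1}$ is the root element with entry $b-PbP=b(1-P)+(1-P)bP$. This entry lies in $\hat fR\hat f$ by \eqref{eq:propagation}, since $1-P\in fRf$ and $P$ commutes with $\hat f$. Thus $h_k=(x_kh_{k-1}x_k^{-1})(x_k\tilde x_k^{-1})\in\St(\hat f)$, which proves \eqref{eq:cone}.
\end{proof}

Together, Lemmas~\ref{lem:thin} and~\ref{lem:fragmentation} give the main result of the section.

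\begin{theorem}\label{thm:boundedgen}
Every element of $\St_4(R)$ is a product of at most $144$ root elements.
\end{theorem}

\section{Groups with Bounded Orbits}\label{s:main}
We now define $\Gamma$ and prove Theorems~\ref{thm:A} and~\ref{thm:B}. For $j=0,1$, apply Lemma~\ref{lem:freegroup} to $B_j$ to obtain $\psi_j,\alpha_j,\beta_j$. Since $B_j$ commutes with $C^{(j)}$, there is an algebra homomorphism
\[
C\otimes\kk[\Phi]\to R,\qquad c\otimes w\mapsto c^{(j)}\psi_j(w).
\]
Let $\rho_j:M\to R^\times$ be its composite with $\rho$. By Lemma~\ref{lem:coefficient}(1), we have $u^{(j)}\rho_j(a)v^{(j)}=\psi_j(\gamma(n))$ for $a\in D_n$. As $\gamma$ visits all of $\Phi$, it follows that for \emph{every} choice of $a_n\in D_n$,
\begin{equation}\label{eq:exhaust}
B_j=\{\alpha_ju^{(j)}\rho_j(a_n)v^{(j)}\beta_j:n\geq1\}\qquad(j=0,1).
\end{equation}
We also put $\rho_2(a):=\bar\rho(a)^{(0)}$, which is injective by Lemma~\ref{lem:coefficient}(3).

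Let $j\in\{0,1,2\}$ and $s\in S$. By Lemma~\ref{lem:coefficient}(2) and Lemma~\ref{lem:E2}, there is an element $\tilde s_j\in\St_{\{1,3\}}$ with matrix $\operatorname{diag}(\rho_j(s),1)$. Fix a presentation of $M$ on the generating set $S$, finite in the effective case. We define $\Gamma$ to be the quotient of $\St_4(R)$ by the relators of this presentation, evaluated at $(\tilde s_j)_{s\in S}$ for $j=0,1,2$. Then $s\mapsto\tilde s_j$ defines homomorphisms $\varphi_j:M\to\Gamma$. By \eqref{eq:colrow}, in $\Gamma$ we have
\begin{equation}\label{eq:conjugate}
\varphi_j(a)x_{12}(1)\varphi_j(a)^{-1}=x_{12}(\rho_j(a))\qquad(a\in M).
\end{equation}
The added relators have trivial matrices, so $\St_4(R)\to\GL_4(R)$ factors through $\Gamma$. The matrix of $\varphi_2(a)$ is $\operatorname{diag}(\rho_2(a),1,1,1)$, and hence $\varphi_2$ is injective. A group with a test sequence is infinite, so $\Gamma$ is infinite.

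\begin{lemma}\label{lem:B}
The group $\Gamma$ has property (B).
\end{lemma}

\begin{proof}
Let $\lambda$ be an embeddable length on $\Gamma$. Call a subset $T\sbs R$ \emph{small} if $\sup_{r\in T}\lambda(x_{12}(r))<\infty$. By the commutator relations, every $x_{ij}(r)$ is a word of bounded length in $x_{12}(r)$ and the elements $x_{kl}(1)$. So if $T$ is small, then $\lambda$ is bounded on all root elements with entries in $T$. Since $x_{12}(rr')=[x_{13}(r),x_{32}(r')]$, the set of products $\{rr':r\in T,\ r'\in T'\}$ is small whenever $T$ and $T'$ are. Finite sets are small as well.

Let $j\in\{0,1\}$. The length $\lambda\circ\varphi_j$ on $M$ is embeddable. By condition (ii) of a test sequence, there are $a_n\in D_n$ with $\sup_n\lambda(\varphi_j(a_n))<\infty$. By \eqref{eq:conjugate}, the set $\{\rho_j(a_n):n\geq1\}$ is small, and by \eqref{eq:exhaust}, so is $B_j$. Lemma~\ref{lem:product} now shows that $R$ is small. Thus $\lambda$ is bounded on the set of all root elements, and by Theorem~\ref{thm:boundedgen} it is bounded on $\Gamma$.
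\end{proof}

In view of Lemma~\ref{lem:actions}, the next two results prove Theorems~\ref{thm:A} and~\ref{thm:B}.

\begin{theorem}\label{thm:fp}
Every finitely generated, recursively presented group embeds into an infinite, finitely presented group with property (B).
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:test}, the given group embeds into a group $M$ as in the effective case. Choose $C$ to satisfy Lemma~\ref{lem:coefficient}(4). Then $R$ is finitely presented, and so is $\St_4(R)$ by Lemma~\ref{lem:KM}. The group $\Gamma$ is obtained by adding finitely many relations. It contains $M$, and it has property (B) by Lemma~\ref{lem:B}.
\end{proof}

\begin{theorem}\label{thm:simple}
Every countable group embeds into an infinite, finitely generated simple group with property (B).
\end{theorem}

\begin{proof}
A countable group embeds into a finitely generated one (see \cite{NN}), and hence into a group $M$ with a test sequence. Choose $C$ to satisfy Lemma~\ref{lem:coefficient}(4$'$). The resulting group $\Gamma$ is finitely generated and nontrivial, so it has a maximal proper normal subgroup $N$. The quotient $\Gamma/N$ is simple and has property (B). It remains to show that $M$ embeds into it.

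By the defining relations of $\St_4(R)$, the set $I:=\{r\in R:x_{ij}(r)\in N\}$ does not depend on $(i,j)$ and is a two-sided ideal. It is proper because $N\neq\Gamma$. If $\varphi_2(h)\in N$, then \eqref{eq:conjugate} gives $x_{12}(1+\rho_2(h))=[\varphi_2(h),x_{12}(1)]\in N$. So $1+\rho_2(h)\in I$, and (4$'$) forces $h=1$.
\end{proof}

\begin{remark}
The uniform bound on the Lipschitz constants in Theorem~\ref{thm:A} cannot be relaxed to any rate of growth. Let $G$ be an infinite, finitely generated group, and let $\omega$ be an unbounded, nondecreasing, concave function with $\omega(0)=0$. Give $\ell^1(G)$ the weight $1+\omega(|x|)$. Translation by $g$ has norm at most $1+\omega(|g|)$ and preserves the closed affine hyperplane $\{\mu:\sum\mu=1\}$. This hyperplane is affinely isomorphic to $\ell^1$, and the orbit of a point mass in it is unbounded.
\end{remark}

\begin{thebibliography}{99}

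\bibitem{AS} N. Alon and J. H. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{BFGM} U. Bader, A. Furman, T. Gelander, and N. Monod, \emph{Property (T) and rigidity for actions on Banach spaces}, Acta Math. \textbf{198} (2007), 57--105.

\bibitem{BGM} U. Bader, T. Gelander, and N. Monod, \emph{A fixed point theorem for $L^1$ spaces}, Invent. Math. \textbf{189} (2012), 143--148.

\bibitem{Bar} L. Bartholdi, \emph{Endomorphic presentations of branch groups}, J. Algebra \textbf{268} (2003), 419--443.

\bibitem{Bel} V. Ya. Belyaev, \emph{Subrings of finitely presented associative rings}, Algebra i Logika \textbf{17} (1978), 627--638.

\bibitem{BIP} D. Burago, S. Ivanov, and L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. \textbf{52} (2008), 221--250.

\bibitem{CFP} J. W. Cannon, W. J. Floyd, and W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. (2) \textbf{42} (1996), 215--256.

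\bibitem{CK} I. Chatterji and M. Kassabov, \emph{New examples of finitely presented groups with strong fixed point properties}, J. Topol. Anal. \textbf{1} (2009), 1--12.

\bibitem{DV} R. K. Dennis and L. N. Vaserstein, \emph{Commutators in linear groups}, $K$-Theory \textbf{2} (1989), 761--767.

\bibitem{DM} C. Dru\c{t}u and J. M. Mackay, \emph{Actions of acylindrically hyperbolic groups on $\ell^1$}, arXiv:2309.12915.

\bibitem{Gar} C. Gartland, \emph{Hyperbolic metric spaces and stochastic embeddings}, arXiv preprint, June 2024.

\bibitem{GVZ} C. Gartland, I. Vergara, and T. Zheng, \emph{$L_1$ actions and embeddings of Property A spaces}, arXiv:2606.17346.

\bibitem{Gro} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003), 73--146.

\bibitem{GS} D. Gruber and A. Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier \textbf{68} (2018), 2501--2552.

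\bibitem{GST} D. Gruber, A. Sisto, and R. Tessera, \emph{Random Gromov's monsters do not act non-elementarily on hyperbolic spaces}, Proc. Amer. Math. Soc. \textbf{148} (2020), 2773--2782.

\bibitem{KM} S. Krsti\'c and J. McCool, \emph{Presenting $\GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra \textbf{141} (1999), 175--183.

\bibitem{LS} T. de Laat and M. de la Salle, \emph{Actions of higher rank groups on uniformly convex Banach spaces}, arXiv preprint, 2023.

\bibitem{Laf} V. Lafforgue, \emph{Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide}, J. Topol. Anal. \textbf{1} (2009), 191--206.

\bibitem{LPS} A. Lubotzky, R. Phillips, and P. Sarnak, \emph{Ramanujan graphs}, Combinatorica \textbf{8} (1988), 261--277.

\bibitem{Mat} J. Matou\v{s}ek, \emph{On embedding expanders into $\ell_p$ spaces}, Israel J. Math. \textbf{102} (1997), 189--197.

\bibitem{NS} A. Naor and L. Silberman, \emph{Poincar\'e inequalities, embeddings, and wild groups}, Compos. Math. \textbf{147} (2011), 1546--1572.

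\bibitem{NN} B. H. Neumann and H. Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{34} (1959), 465--479.

\bibitem{Ols} A. Yu. Ol'shanskii, \emph{On subgroup distortion in finitely presented groups}, Sb. Math. \textbf{188} (1997), 1617--1664.

\bibitem{Opp} I. Oppenheim, \emph{Banach property (T) for $\mathrm{SL}_n(\Z)$ and its applications}, Invent. Math. \textbf{234} (2023), 893--930.

\bibitem{Osa} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem{Pel} A. Pe\l czy\'nski, \emph{Projections in certain Banach spaces}, Studia Math. \textbf{19} (1960), 209--228.

\bibitem{Sha} Y. Shalom, \emph{Bounded generation and Kazhdan's property (T)}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{90} (1999), 145--168.

\bibitem{Wea} N. Weaver, \emph{Lipschitz algebras}, 2nd ed., World Scientific, 2018.

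\end{thebibliography}
\end{document}
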